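\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\eee}{\mathrm e}
\newcommand{\ud}{\mathrm{\,d}}

\title{Classification of radial multi-bubble solutions\\ for the energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
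We determine the dynamics of radial solutions of the focusing energy-critical Schr\"odinger equation which decompose into any number of ground states and a radiation term. In dimension $N\geq7$, for arbitrary radiation, such a solution cannot blow up in finite time. Its outer bubble converges, consecutive phases form a right angle, and the inner scales obey universal power laws. In dimension $6$ the same holds, with iterated exponential rates, under a mild condition on the radiation. In dimension $5$ there is no global pure multi-bubble with more than one bubble. This proves the right-angle conjecture of Jendrej, Li and Xu, and their non-existence conjecture in dimension $5$.

We also prove soliton resolution, in every dimension $N\geq5$, for all radial solutions which stay close to multi-bubbles in the scale-invariant supremum norm. The main tool is a global space-time estimate near a multi-bubble.
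\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
Let $N\geq5$, $a:=\frac{N-2}2$ and $\alpha:=\frac4{N-2}$. We study radial solutions of
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u):=|u|^\alpha u,\qquad x\in\bR^N.
\end{equation}
The equation is locally well-posed in $\cE:=\dot H^1_{\rm rad}(\bR^N;\mathbb C)$, see \cite{CW,KV}, and conserves the energy
\[
E(u):=\int\Big(\frac12|\nabla u|^2-\frac1{2+\alpha}|u|^{2+\alpha}\Big)\ud x.
\]
The energy is unchanged by the scaling $v_\lambda(x):=\lambda^{-a}v(x/\lambda)$. The \emph{bubbles} are the stationary solutions $\eee^{i\theta}W_\lambda$, where
\[
W(x):=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-a}.
\]

The dynamics below the energy $E(W)$ was described by Kenig and Merle \cite{KeMe} and Killip and Visan \cite{KV}, and at this energy by Duyckaerts and Merle \cite{DM} and Li and Zhang \cite{LZ}. In dimension $3$, Nakanishi and Roy \cite{NR} went slightly above $E(W)$, while Ortoleva and Perelman \cite{OP} and Schmid \cite{Sch} found one-bubble solutions with a continuum of rates.

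According to the \emph{Soliton Resolution Conjecture}, a bounded radial solution splits asymptotically into bubbles and radiation. This is a theorem for the wave equation \cite{DKM,JL23}. It raises a second question: which configurations of bubbles occur, and how do they move? Jendrej \cite{J17} constructed a two-bubble solution of \eqref{eq:nls} without radiation for $N\geq7$, and Jendrej, Li and Xu \cite{JLX} did so for $N=6$. In both examples the phases differ by $\frac\pi2$. It is conjectured in \cite{JLX} that no other angle is possible, and that no such solution exists for $N\leq5$.

For parabolic equations, Kim and Merle \cite{KM} classified the radial multi-bubble dynamics in high dimensions; see Jeong and Kim \cite{JK} for dimension $6$. For wave equations, see the rigidity results \cite{JL18,JYZ,Shen}. Towers of bubbles were constructed for wave maps in \cite{HK} and for Schr\"odinger maps in \cite{Yin}. We know of no earlier classification of solutions of \eqref{eq:nls} with several bubbles in dimension $N\geq5$.

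\subsection{Main results}
As in \cite{J17,JLX}, we work in the negative time direction; the other one follows from the symmetry $u(t)\mapsto\bar u(-t)$. Let $u:(T_-,T_0]\to\cE$ be a solution which is maximal to the left. We say that $u$ \emph{resolves into $J\geq1$ bubbles with radiation $u^*\in\cE$} if there are functions $\theta_j(t)$, $\lambda_j(t)$ such that, as $t\to T_-$,
\begin{equation}\label{eq:res}
\Big\|u(t)-u_L(t)-\sum_{j=1}^J\eee^{i\theta_j(t)}W_{\lambda_j(t)}\Big\|_\cE+\sum_{j=2}^J\frac{\lambda_j(t)}{\lambda_{j-1}(t)}\to0.
\end{equation}
Here $u_L(t):=\eee^{it\Delta}u^*$ if $T_-=-\infty$. If $T_->-\infty$, then $u_L(t):=u^*$ and we require $\lambda_1(t)\to0$. We call $u$ a \emph{pure $J$-bubble} if $T_-=-\infty$ and $u^*=0$. Set
\[
\omega:=\|W\|_{L^2}^{-2}\int W^{1+\alpha}\ud x,
\]
so that $\omega=1$ for $N=6$.

\begin{mainthm}\label{thm:class}
Suppose that $u$ resolves into $J\geq1$ bubbles with radiation $u^*$. Assume that $N\geq7$, or that $N=6$ and $u^*\in\dot H^{1-s}\cap\dot H^{1+s}$ for some $s>0$. Then $T_-=-\infty$, and there are $\ell_1>0$ and $\theta_*\in\bR$ such that, as $t\to-\infty$,
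\[
\lambda_1(t)\to\ell_1,\qquad \eee^{i\theta_j(t)}\to i^{\,j-1}\eee^{i\theta_*}\quad(1\leq j\leq J).
\]
For $2\leq j\leq J$ the scales behave as follows.
\begin{enumerate}
\item If $N\geq7$, then $\lambda_j(t)\sim\ell_j|t|^{-\beta_j}$, where
\[
\beta_j:=\frac12\Big(\Big(\frac{N-2}{N-6}\Big)^{j-1}-1\Big),\qquad \ell_j:=\Big(\frac{\beta_j\ell_{j-1}^a}{\omega}\Big)^{\frac2{N-6}}.
\]
\item If $N=6$, then $\log\lambda_j(t)\sim-\int_t^{T_0}\lambda_{j-1}^{-2}\ud t'$. If in addition $u^*=0$, then $\lambda_2(t)\sim C\eee^{-|t|/\ell_1^2}$ for some $C>0$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:five}
For $N=5$ there is no pure $J$-bubble with $J\geq2$.
\end{mainthm}

The decomposition \eqref{eq:res} is itself a consequence of a much weaker property. Let $\|v\|_*:=\sup_x|x|^a|v(x)|$, so that $\|v\|_*\lesssim\|v\|_\cE$, and
\[
d_J(v):=\inf_{\theta_j,\lambda_j}\Big(\Big\|v-\sum_{j=1}^J\eee^{i\theta_j}W_{\lambda_j}\Big\|_*+\sum_{j=2}^J\frac{\lambda_j}{\lambda_{j-1}}\Big).
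\]

\begin{mainthm}\label{thm:res}
For $N\geq5$ and $J\geq1$ there is $\eps_0>0$ with the following property. If $d_J(u(t))\leq\eps_0$ for all $t$ close to $T_-$, then $u$ resolves into $J'$ bubbles for some $1\leq J'\leq J$. If $T_-=-\infty$, then $J'=J$ and $\lambda_1(t)/\sqrt{|t|}\to0$. If $T_->-\infty$, then $\lambda_1(t)/\sqrt{t-T_-}\to0$.
\end{mainthm}

\begin{remark}
Up to scaling, rotation of the phase and translation in time, every pure two-bubble in dimension $6$ therefore satisfies
\[
\big\|u(t)-\big({-}iW+W_{\eee^{-|t|}}\big)\big\|_\cE\to0,
\]
which is the behavior found in \cite{JLX}. For $N\geq7$ every pure two-bubble behaves like the solution of \cite{J17}.
\end{remark}

\begin{remark}
The radiation may be large in Theorems~\ref{thm:class} and \ref{thm:res}, and $\eps_0$ does not depend on the energy. Since $\|\eee^{it\Delta}u^*\|_*\to0$ (by density), the hypothesis of Theorem~\ref{thm:res} is also necessary when $T_-=-\infty$.
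\end{remark}

\begin{remark}
We do not prove that every bounded solution approaches the set of multi-bubbles, so the Soliton Resolution Conjecture is not settled here. By Theorem~\ref{thm:class}, for $N\geq7$ it would exclude radial type II blow-up in finite time. We do not address uniqueness, nor existence for $J\geq3$.
\end{remark}

\subsection{Outline of the proof}
Write $u$ as a sum of bubbles and a remainder $g$. Set
\begin{equation}\label{eq:delta}
\delta_j:=\Big(\frac{\lambda_j}{\lambda_{j-1}}\Big)^a,\qquad k_j:=\frac{\delta_j}{\lambda_j^2},\qquad \varphi_j:=\theta_j-\theta_{j-1}\qquad(2\leq j\leq J),
\end{equation}
with $\delta_1=\delta_{J+1}=k_1=\varphi_1=0$. The pair $P_j:=(\theta_j,\log\lambda_j)$ formally solves
\begin{equation}\label{eq:formal}
P_j'=v_j:=\omega k_j\,(a\cos\varphi_j,\ \sin\varphi_j).
\end{equation}
Following the scheme of Kim and Merle \cite{KM}, we justify this system up to errors which are integrable in time. For the heat flow the required space-time bound comes from the dissipation of energy. Here we obtain it from dispersion, in the form $|x|^{-1}\nabla g\in L^2_{t,x}$.

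In Section~\ref{sec:lin} we prove a smoothing estimate for the flow linearized around a slowly moving multi-bubble. This requires the absence of radial embedded eigenvalues, which we prove by a sign argument for a fourth-order equation, in the spirit of Leighton and Nehari \cite{LN}. A comparison argument for the corresponding question on the cubic equation in $\bR^3$ is due to Li and Yang \cite{LY}.

In Section~\ref{sec:mod} we derive the modulation equations. Each bubble moves on the unstable manifold of $W$, found in \cite{DM,LZ}, so that $g$ is controlled by its past alone. As in \cite{GNT,JLX}, we use localized orthogonality conditions and then correct the parameters. In low dimensions a correction linear in $g$ leaves an error which the space-time bound does not control. We define the correction instead by a differential equation in the radius.

In Section~\ref{sec:proofs} we close the space-time bound with a Lyapunov function for \eqref{eq:formal}, and we prove the three theorems.

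\subsection{Notation}
All functions are radial. We write $r=|x|$, $\la v,w\ra:=\Re\int\bar vw\ud x$, $\Lambda:=a+r\partial_r$ and $|h|_1:=|h|+r|\partial_rh|$. We fix a smooth cut-off $\chi$, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Implicit constants may depend on $N$ and $J$.

A \emph{weight of order $\gamma$} is a locally Lipschitz function $m(r)>0$ with $|rm'|\leq\gamma m$. For $\gamma\leq\frac14$, let $X_m$ and $Y_m$ be the completions of the radial test functions for the norms
\[
\|g\|_{X_m}:=\|mr^{-1}\nabla g\|_{L^2}\simeq\big\|mr^{-2}|g|_1\big\|_{L^2},\qquad
\|F\|_{Y_m}:=\|mr\nabla F\|_{L^2}\simeq\big\|m|F|_1\big\|_{L^2}.
\]
The equivalences follow from Hardy's inequality, as $N\geq5$. We omit $m$ when $m=1$. We use the smoothing estimate of \cite{KY,Vi} and its dual: for $|s|<\frac12$,
\begin{equation}\label{eq:kato}
\|r^{-1-s}\nabla\eee^{it\Delta}h\|_{L^2_{t,x}}\lesssim\|h\|_{\dot H^{1+s}},\qquad
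\Big\|\int\eee^{-it\Delta}F(t)\ud t\Big\|_{\dot H^{1+s}}\lesssim\|r^{1-s}\nabla F\|_{L^2_{t,x}}.
\end{equation}
On compact time intervals a solution has $\nabla f(u)\in L^{2(N+2)/(N+4)}_{t,x}$. Hence $u\in L^2_{\rm loc}X$, by \eqref{eq:kato}, the Strichartz estimates and the Christ--Kiselev lemma.

\section{Linear estimates}\label{sec:lin}
\subsection{Linearization near a ground state}
Let $L^+:=-\Delta-(1+\alpha)W^\alpha$ and $L^-:=-\Delta-W^\alpha$. For $h=h_1+ih_2$ set
\[
Zh:=i\Delta h+if'(W)h=L^-h_2-iL^+h_1.
\]
We use the following facts from \cite{Rey,DM,LZ}. For real $h\in\cE$ we have $\la h,L^-h\ra\geq0$, with equality only on $\spn(W)$. If $\la h,W^{1+\alpha}\ra=0$, then $\la h,L^+h\ra\geq0$, with equality only on $\spn(\Lambda W)$. There are $\nu>0$ and a Schwartz function $\mathcal Y\neq0$ with $Z\mathcal Y=\nu\mathcal Y$. Put
\[
(\Xi_1,\Xi_2,\Xi_3):=(iW,-\Lambda W,\mathcal Y),\qquad(\Theta_1,\Theta_2):=\|W\|_{L^2}^{-2}(-i\Lambda W,W).
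\]
Then $Z\Xi_1=Z\Xi_2=0$. Since $\la W,\Lambda W\ra=-\|W\|_{L^2}^2$ and $|\Theta_k|_1\in L^2$, we have
\begin{equation}\label{eq:Theta}
\la\Theta_k,Zh\ra=0\quad(h\in X),\qquad\la\Theta_k,\Xi_l\ra=1_{k=l}.
\end{equation}

\begin{lemma}\label{lem:embedded}
Let $\tau\in\bR\setminus\{0\}$. The system $L^+p=\tau q$, $L^-q=\tau p$ has no smooth real radial solution on $\bR^N$ which decays exponentially with its derivatives and satisfies $p\sim r^{-\frac{N-1}2}\eee^{-\sqrt{|\tau|}r}$ at infinity.
\end{lemma}
\begin{proof}
For a function $\phi$ on $(0,\infty)$ define
\[
p_\phi:=-\frac{(r^NW^2\phi)'}{r^{N-1}W}=-rW\phi'-2(W+\Lambda W)\phi,\qquad \cA\phi:=r^NW^2\Big(\frac{L^+p_\phi}W\Big)'.
\]
The operator $\cA$ is of order four, formally symmetric for the measure $\mathrm dr$, with leading coefficient $A:=r^{N+1}W^2$. From $L^+W=-\alpha W^{1+\alpha}$ we get $\cA1=-c$, where $c:=-2\alpha r^NW^2(W^\alpha)'>0$. Thus $\cA+c$ is symmetric and annihilates constants, so
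\[
\cA+c=-\partial_r\cS\partial_r,\qquad\cS=-\partial_rA\partial_r+B,
\]
for a rational function $B$.

We claim that $\cS\geq0$ on $C_c^\infty(0,\infty)$. Given $\psi$ in this space, choose a primitive $\phi$ with $\la p_\phi,W^{1+\alpha}\ra=0$. This is possible because $\la W+\Lambda W,W^{1+\alpha}\ra=\int W^{2+\alpha}\neq0$. Then
\[
\int_0^\infty\psi\,\cS\psi\ud r=\int_0^\infty p_\phi L^+p_\phi\,r^{N-1}\ud r+\int_0^\infty c\phi^2\ud r\geq0.
\]

Suppose that $(p,q)$ exists, and define $\phi$ by $r^NW^2\phi=\int_r^\infty Wp\,\rho^{N-1}\ud\rho$. Then $p=p_\phi$. Integrating $L^-q=\tau p$ from infinity gives $(q/W)'=\tau r\phi$, hence $\cA\phi=\tau^2A\phi$. Therefore $\psi:=\phi'$ solves
\[
\cS\psi=\int_r^\infty(\tau^2A+c)\phi\ud\rho.
\]
For large $r$ we have $W\phi=O(p/r)$, so $\psi<0$ there. If $\psi$ had a largest zero $r_1>0$, then $\psi<0$, $\phi>0$ and $\cS\psi>0$ on $(r_1,\infty)$. This gives $\int_{r_1}^\infty\psi\,\cS\psi<0$, contrary to the claim. Hence $\psi<0$ and $\phi>0$ on $(0,\infty)$.

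On the other hand $\tau\la W,p\ra=\la L^-W,q\ra=0$, so $r^N\phi\to0$ as $r\to0$. Integrating by parts,
\[
\tau^2\int_0^\infty A\phi=\int_0^\infty\cA\phi=2\alpha\int_0^\infty W^{1+\alpha}p\,r^{N-1}\ud r=-\int_0^\infty c\phi,
\]
which contradicts $\phi>0$.
\end{proof}

\subsection{The resolvent}
Whenever a complex spectral parameter appears, we complexify our real vector spaces. An element is then a pair $(h_1,h_2)$ of complex functions, and $Z_0:=i\Delta$ acts as $\pm i\Delta$ on $h_1\pm ih_2$. Let $\cR(z):=(z-Z_0)^{-1}$ for $\Re z>0$.

We identify $X$ and $Y$ with $L^2(\mathrm dr/r)$ by $g\mapsto r^{a}\partial_rg$ and $F\mapsto r^{a+2}\partial_rF$. Let $\Pi_R$ be the multiplication by $1_{1/R\leq r\leq R}$ in this representation. On each component $h_1\pm ih_2$, the kernel of $\cR(z)$ is a constant multiple of $\mathrm J_{N/2}(\kappa r_<)\mathrm H^{(1)}_{N/2}(\kappa r_>)$. Here $\kappa^2=\pm iz$, $\Im\kappa>0$, and $r_<$, $r_>$ are the smaller and the larger of the two radii. The asymptotics of Bessel functions at $0$ and $\infty$ give
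\begin{equation}\label{eq:bessel}
\big|\mathrm J_{N/2}(\kappa r_<)\mathrm H^{(1)}_{N/2}(\kappa r_>)\big|\lesssim(r_</r_>)^{1/2}.
\end{equation}
The kernel extends continuously to $\Re z\geq0$ and tends to $0$ pointwise as $z\to\infty$. So $\cR(z):Y_m\to X_m$ is uniformly bounded for $\Re z\geq0$. Moreover, $\Pi_R\cR(z):Y\to X$ is Hilbert--Schmidt, is norm continuous in $z$, and tends to $0$ as $z\to\infty$.

Let $\cG F(t):=\int_{-\infty}^t\eee^{i(t-t')\Delta}F(t')\ud t'$. By Plancherel's theorem,
\begin{equation}\label{eq:G}
\|\cG F\|_{L^2X_m}\lesssim\|F\|_{L^2Y_m}.
\end{equation}
By \eqref{eq:bessel}, this improves by a factor $\eps^{1/4}$ if $\nabla F$ is supported in one of the regions $r\leq\eps\rho$, $r\geq\rho$ and $\nabla\cG F$ is measured in the other.

\begin{lemma}\label{lem:spec}
Let $\Re z\geq0$ and $g\in\cR(z)Y$. If $(z-Z)g\in\spn(\Xi_l)$, then $g\in\spn(\Xi_l)$.
\end{lemma}
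\begin{proof}
The space $\spn(\Xi_l)$ is invariant under $Z$, with eigenvalues $0$ and $\nu$. Also $\Xi_l=\cR(z)(z-Z_0)\Xi_l$. Below, $h$ denotes $g$ minus a suitable element of this space.

\emph{Case $z=0$.} By \eqref{eq:Theta}, $Zg$ is a multiple of $\mathcal Y$, so we can arrange that $Zh=0$. Radial solutions which are regular at the origin are determined by their value there. Hence $h\in\spn(\Xi_1,\Xi_2)$.

\emph{Case $\Re z>0$.} Here $g\in H^2$, and we can arrange that $(z-Z)h\in\spn(\mathcal Y)$. The space $V:=\spn(h,\mathcal Y)$ is invariant under $Z$, with spectrum in $\Re z>0$. The Hermitian form $\int(\bar h_1L^+h_1+\bar h_2L^-h_2)$ is preserved by $\eee^{tZ}$, so it vanishes on $V$. An element of $V$ whose first component is orthogonal to $W^{1+\alpha}$ therefore lies in $\ker Z$, and so is zero. Thus $\dim V=1$.

\emph{Case $z=i\tau\neq0$.} We can arrange that $(z-Z)h=0$, and then $h=\cR(z)(Z-Z_0)h$. The pair $(p,q):=(h_1,-ih_2)$ solves the system of Lemma~\ref{lem:embedded}. For $r^{(N-1)/2}(p\pm q)$ this is, at infinity, an integrable perturbation of a system with constant coefficients. By Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL}, it has a basis of solutions behaving like $\eee^{\pm\sqrt{|\tau|}r}$ and $\eee^{\pm i\sqrt{|\tau|}r}$. The growing mode is absent since $h\in X$. One of the oscillating modes is absent by the formula $h=\cR(z)(Z-Z_0)h$, as $W^\alpha\lesssim r^{-4}$. The other is absent because the flux $r^{N-1}\Im(\bar pp'+\bar qq')$ is constant and vanishes at $r=0$. So $(p,q)$ is a multiple of the decaying solution, which can be taken real. Lemma~\ref{lem:embedded} gives $h=0$.
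\end{proof}

We next parametrize the unstable manifold of $W$. Let $\cB$ be the space of radial $C^2$ functions with the norm $\sup_xW^{-1}\sum_{n\leq2}(1+r)^n|\nabla^nh|$.

\begin{lemma}\label{lem:Q}
There is an analytic curve $Q(b)\in\cB$, defined for small real $b$, such that
\[
Q(0)=W,\qquad\partial_bQ(0)=\mathcal Y,\qquad i\big(\Delta Q+f(Q)\big)=\nu b\,\partial_bQ.
\]
\end{lemma}
\begin{proof}
We look for $Q=W+h$, where $h=\sum_{n\geq1}b^nQ_n$ and $Q_1=\mathcal Y$. For $n\geq2$, $(n\nu-Z)Q_n$ must be the $n$-th coefficient of
\[
i\big(f(W+h)-f(W)-f'(W)h\big)=W^{1+\alpha}\Phi(h/W),
\]
where $\Phi$ is real-analytic near $0$ and vanishes to second order. The operator $(n\nu-Z_0)^{-1}$ is a convolution with an exponentially decaying kernel, and has norm $O(1/n)$ on $\cB$. Its product with $Z-Z_0$ is compact on $\cB$. By Lemma~\ref{lem:spec}, $n\nu$ is not an eigenvalue of $Z$. Hence $(n\nu-Z)^{-1}$ is bounded on $\cB$, uniformly in $n\geq2$. Since $W^{-1}\cB$ is a Banach algebra, the contraction principle applies in the norm $\sum_nb_0^n\|Q_n\|_\cB$ for $b_0$ small.
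\end{proof}

\subsection{Smoothing near a multi-bubble}
Fix radial $\zeta_1,\zeta_2,\zeta_3\in C_c^\infty(\bR^N\setminus\{0\})$ with $\la\zeta_k,\Xi_l\ra=1_{k=l}$, and set
\[
\cK g:=if'(W)g-\sum_{k=1}^3\la\zeta_k,Zg+g\ra\,\Xi_k.
\]
This operator maps $X_{1/w}$ to $Y_w$ for $w:=\max(r,1/r)^{1/4}$. Hence, for weights of order $\frac18$,
\begin{equation}\label{eq:KR}
\|\cK-\cK^R\|_{X_m\to Y_m}\lesssim R^{-1/8},\qquad\cK^R:=\Pi_R\cK\Pi_R.
\end{equation}
In particular $\cK\cR(z)$ is compact on $Y$, is norm continuous in $z$, and tends to $0$ at infinity.

Suppose that $F=\cK\cR(z)F$ with $\Re z\geq0$. Then $g:=\cR(z)F$ lies in $\spn(\Xi_l)$ by Lemma~\ref{lem:spec}. Pairing $(z-Z_0)g=\cK g$ with $\zeta_k$ gives $(z+1)\la\zeta_k,g\ra=0$, so $g=0$ and $F=0$. It follows that $(1-\cK\cR(z))^{-1}$ is bounded and holomorphic in $\Re z>0$. The same holds for $\cK^R$, uniformly for large $R$. By the Paley--Wiener theorem, $1-\cK^R\cG$ has a bounded causal inverse. Thus, for every interval $I$,
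\begin{equation}\label{eq:frozen}
\|F\|_{L^2(I;Y)}\lesssim\|F-\cK^R\cG(1_IF)\|_{L^2(I;Y)}.
\end{equation}

Given parameters $\theta_j(t)$, $\lambda_j(t)$, let $S_jh:=\eee^{i\theta_j}h_{\lambda_j}$ and $\cK_j(t):=\lambda_j^{-2}S_j\cK S_j^{-1}$. These operators are uniformly bounded from $X_m$ to $Y_m$.

\begin{proposition}\label{prop:lin}
There are $\eps,\gamma_0,C>0$ with the following property. Let $m$ be a weight of order $\gamma_0$ and $I$ a compact interval. Suppose that the parameters are $C^1$ on $I$, with
\[
\lambda_j|\lambda_j'|+\lambda_j^2|\theta_j'|\leq\eps\quad(1\leq j\leq J),\qquad\lambda_j\leq\eps\lambda_{j-1}\quad(2\leq j\leq J).
\]
If $g\in L^2(I;X_m)$ and $g=h+\cG\big(1_I\sum_j\cK_jg\big)$ on $I$, then $\|g\|_{L^2(I;X_m)}\leq C\|h\|_{L^2(I;X_m)}$.
\end{proposition}
\begin{proof}
We choose $R$ large, then $\gamma_0\leq\frac18$ with $R^{\gamma_0}\leq2$, then $L$ and $M$ large, and finally $\eps$ small. Norms without an index are those of $L^2(I;X_m)$ or $L^2(I;Y_m)$.

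\textbf{Step 1: freezing the parameters.}
For each $j$, divide $I$ into consecutive \emph{$j$-cells} on which $\int\lambda_j^{-2}\ud t=L$; the last one may be shorter. Mark every $M$-th cell, choosing the offset so that the marked cells carry at most $M^{-1}\|g\|^2$ of $\|g\|^2$. Cut $I$ into \emph{$j$-blocks} at the end of each marked cell. On a block, $P_j$ varies by $O(\eps LM)$.

On each $j$-block, let $K_j$ be $\lambda_j^{-2}S_j\cK^RS_j^{-1}$ evaluated at its first point, and let $F_j:=K_jg$. By \eqref{eq:KR} and the smoothness of the coefficients of $\cK$, we have $\|K_j-\cK_j\|_{X_m\to Y_m}\lesssim R^{-1/8}$ for small $\eps$. So \eqref{eq:G} gives
\begin{equation}\label{eq:gF}
g=\wt h+\sum_j\cG F_j,\qquad\|\wt h\|\lesssim\|h\|+R^{-1/8}\|g\|.
\end{equation}

\textbf{Step 2: distant times.}
Let $n\leq\min(j,l)$, and let $t'<t$ be separated by a whole $n$-cell. Put $\lambda:=\lambda_n(t)$ and $\hat\lambda:=\lambda_n(t')$. Then $t-t'\gtrsim L\max(\lambda,\hat\lambda)^2$. The function $\nabla F_l(t')$ is supported in $r\leq2R\hat\lambda$, and $K_j(t)$ only depends on the gradient in $r\leq2R\lambda$. By the $L^1\to L^\infty$ dispersive estimate, the ratio of $\|K_j(t)\eee^{i(t-t')\Delta}F_l(t')\|_{Y_m}$ to $\|F_l(t')\|_{Y_m}$ is at most
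\[
C_R\frac{(\lambda\hat\lambda)^a}{(t-t')^{a+1}}\frac{m(\lambda)}{m(\hat\lambda)}\lesssim C_R\frac{\lambda\hat\lambda}{(t-t')^2}\lesssim\frac{C_R\min(\lambda,\hat\lambda)}{L^{1/2}(t-t')^{3/2}}.
\]
By Schur's test, any set of such pairs $(t,t')$ contributes $O(C_RL^{-1}\|g\|)$ to $K_j\cG F_l$.

\textbf{Step 3: inversion.}
On a $j$-block $B$ starting at $t_B$,
\[
F_j-K_j\cG(1_BF_j)=K_j\wt h+K_j\cG(1_{t<t_B}F_j)+\sum_{l\neq j}K_j\cG F_l.
\]
All terms have their gradients in a fixed annulus, on which $m$ is constant up to a factor $4$. We apply \eqref{eq:frozen}, rescaled, and sum the squares over $B$.

In the second term on the right, the marked cells preceding the blocks contribute $O(M^{-1/2}\|g\|)$ by \eqref{eq:G}. Earlier cells fall under Step 2. In the last term, use the $n$-cells with $n=\min(j,l)$. If $t$ and $t'$ lie in the same cell or in adjacent ones, the two annuli are separated by a ratio $O(R^2\eps)$, and the improved form of \eqref{eq:G} applies. The other pairs fall under Step 2. Altogether
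\[
\|F_j\|\lesssim\|h\|+\big(R^{-1/8}+M^{-1/2}+C_RL^{-1}+C_R\eps^{1/4}\big)\|g\|,
\]
with an implicit constant independent of $R$, $L$ and $M$. We conclude by \eqref{eq:gF} and \eqref{eq:G}.
\end{proof}

\section{Modulation Analysis}\label{sec:mod}
In this section $d_J(u(t))\leq\eps_0$ on $(T_-,T_0]$, with $\eps_0$ small, and $m$ is a $C^1$ weight of order $\gamma_0$ which is bounded above and below. The constants do not depend on $m$.

\subsection{Basic modulation}
We define $(\theta_j,\lambda_j,b_j)$ by
\begin{equation}\label{eq:orth}
\la\zeta_k,S_j^{-1}u-Q(b_j)\ra=0,\qquad k=1,2,3.
\end{equation}
These conditions decouple in $j$. At $u=S_jW$ and $b_j=0$, their Jacobian in $(\theta_j,\log\lambda_j,b_j)$ is minus the identity. Two sums of $J$ separated bubbles which are close in $\|\cdot\|_*$ have close parameters, the phases being taken modulo $2\pi$. So the implicit function theorem yields $C^1$ parameters on $(T_-,T_0]$. We set
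\[
U_j:=S_jQ(b_j),\qquad U:=\sum_jU_j,\qquad g:=u-U,
\]
and we have
\[
\eps(t):=\|g\|_*+\sum_j|b_j|+\sum_{j\geq2}\frac{\lambda_j}{\lambda_{j-1}}\lesssim\eps_0.
\]
\emph{The symbol $o_\eps(1)$ stands for a quantity bounded by $C\eps(t)^\kappa$, for some $\kappa=\kappa(N)>0$.}

Let $c_j:=(\lambda_j^2\theta_j',\ \lambda_j\lambda_j',\ \lambda_j^2b_j'-\nu b_j)$ and $\Xi(b):=(iQ,-\Lambda Q,\partial_bQ)$. By Lemma~\ref{lem:Q} we have $|\Xi_k(b)-\Xi_k|_1\lesssim|b|W$ and
\begin{equation}\label{eq:g}
\partial_tg-i\Delta g=G:=i\Big(f(u)-\sum_jf(U_j)\Big)-\sum_j\lambda_j^{-2}S_j\big(c_j\cdot\Xi(b_j)\big).
\end{equation}
Let $\sigma:=1$ if $N\in\{5,6\}$ and $\sigma:=1/a$ if $N\geq7$. With $m_j:=m(\lambda_j)$ and the notation \eqref{eq:delta}, define
\[
\cI_m:=\sum_{j=2}^J\frac{m_j^2\delta_j^{1+\sigma}}{\lambda_j^2},\qquad\cD_m:=\|g\|_{X_m}^2+\cI_m,\qquad\cD^*:=\cD+\sum_{j=1}^J\frac{b_j^2}{\lambda_j^2}.
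\]
Finally, let $V_j:=\sum_{l\neq j}W_{\lambda_l}$ and $\Omega_j:=\{\lambda_j\lambda_{j+1}\leq r^2\leq\lambda_j\lambda_{j-1}\}$, where $\lambda_0=\infty$ and $\lambda_{J+1}=0$. On $\Omega_j$ we have $V_j\lesssim W_{\lambda_j}$ and $r^aV_j=o_\eps(1)$.

\begin{lemma}\label{lem:basic}
We have
\begin{gather}
|c_j|\lesssim\eps,\qquad m_j\lambda_j^{-1}|c_j|+\|G\|_{Y_m}\lesssim\cD_m^{1/2},\label{eq:c}\\
\Big\|G-\sum_j\cK_jg\Big\|_{Y_m}\lesssim o_\eps(1)\|g\|_{X_m}+\cI_m^{1/2},\label{eq:GK}\\
(b_j^2)'\geq\nu\lambda_j^{-2}b_j^2-C\cD.\label{eq:b}
\end{gather}
\end{lemma}
\begin{proof}
Write $Q=Q(b_j)$. The function $g_j:=S_j^{-1}u-Q$ satisfies
\[
\lambda_j^2\partial_tg_j=i\big(\Delta g_j+f(Q+g_j)-f(Q)\big)-c_{j1}ig_j+c_{j2}\Lambda g_j-c_j\cdot\Xi(b_j).
\]
On an annulus $A$ containing the supports of the $\zeta_k$, we have $g_j=S_j^{-1}g+O(\delta_j+\delta_{j+1})=O(\eps)$. Differentiating \eqref{eq:orth} gives $c_{jk}=\la\zeta_k,Zg_j\ra+O(\eps\|g_j\|_{L^2(A)})$. In particular $|c_j|\lesssim\eps$. Using \eqref{eq:orth} again, and $\|S_j^{-1}g\|_{L^2(A)}\lesssim\lambda_jm_j^{-1}\|g\|_{X_m}$, we get
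\[
m_j\lambda_j^{-1}\big|c_{jk}-\la\zeta_k,(Z+1)S_j^{-1}g\ra\big|\lesssim\eps\|g\|_{X_m}+\cI_m^{1/2}.
\]
This gives the second bound on $c_j$. It also reduces \eqref{eq:GK} to the same estimate for
\[
\cN:=f(u)-\sum_lf(U_l)-\sum_lf'(S_lW)g.
\]

Work on $\Omega_j$ and let $h:=u-U_j$. We have $|U_j|\simeq|U_j|_1\simeq W_{\lambda_j}$. Using Taylor's formula where $|h|\leq\frac12|U_j|$, and estimating each term separately elsewhere,
\[
|f(U_j+h)-f(U_j)-f'(U_j)h|_1\lesssim(W_{\lambda_j}+|h|)^{\alpha-1}|h|\,\big(|g|_1+V_j\big).
\]
The factor $(W_{\lambda_j}+|h|)^{\alpha-1}|h|$ is $o_\eps(1)r^{-2}$. It is $O(W_{\lambda_j}^\alpha)$ where $|g|\leq W_{\lambda_j}$, and elsewhere $V_j\lesssim|g|$. The remaining terms of $\cN$ are bounded directly, and we obtain
\begin{equation}\label{eq:N}
|\cN|_1\lesssim o_\eps(1)r^{-2}|g|_1+W_{\lambda_j}^\alpha V_j\qquad\text{on }\Omega_j.
\end{equation}
On $\Omega_j$ the sum $V_j$ is dominated by the two neighboring bubbles. With $\varrho:=(\lambda_{j-1}/\lambda_j)^{1/2}=\delta_j^{-1/(2a)}$, a change of variables gives
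\begin{align*}
\|mW_{\lambda_j}^\alpha W_{\lambda_{j-1}}\|_{L^2(\Omega_j)}&\lesssim m_j\lambda_j^{-1}\varrho^{-2a}\big(1+\varrho^{a-3+\gamma_0}\big),\\
\|mW_{\lambda_{j-1}}^\alpha W_{\lambda_j}\|_{L^2(\Omega_{j-1})}&\lesssim m_j\lambda_j^{-1}\varrho^{-a-3+\gamma_0}.
\end{align*}
By the choice of $\sigma$, both are $O(\cI_m^{1/2})$. This proves \eqref{eq:GK}, and hence the bound on $G$. Finally, \eqref{eq:b} follows from $\lambda_j^2b_j'=\nu b_j+c_{j3}$.
\end{proof}

\subsection{Refined modulation}
For $P=(\theta,\log\lambda)$ let $\Psi(P):=\lambda^{-2}\eee^{i\theta}\big((\Theta_1)_\lambda,(\Theta_2)_\lambda\big)$. Then $|\Psi|_1+|\partial_P\Psi|_1\lesssim\lambda^{-2}W_\lambda$. Define
\[
\Gamma_j:=P_j'+\la\Psi(P_j),\partial_tg\ra\in\bR^2,
\]
where the term containing $\Delta g$ is integrated by parts once. Recall $v_j$ from \eqref{eq:formal}.

\begin{lemma}\label{lem:Gamma}
We have
\begin{align}
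|\Gamma_j-v_j|&\leq o_\eps(1)\,(m_j\lambda_j)^{-1}\cD_m^{1/2}&&\text{if }N\in\{5,6\},\label{eq:Glin}\\
|\Gamma_j-v_j|&\lesssim o_\eps(1)k_j+(k_j\cD^*)^{1/2}+\cD^*&&\text{if }N\geq6.\label{eq:Gquad}
\end{align}
\end{lemma}
\begin{proof}
Let $\cN_0:=f(U)-\sum_lf(U_l)$ and $\cN_j:=f(U+g)-f(U)-f'(S_jW)g$. We pair \eqref{eq:g} with $\Psi(P_j)$. We use \eqref{eq:Theta} and the bound $\int W_\lambda W_\mu\lesssim(\lambda/\mu)^a\mu^2$ for $\lambda\leq\mu$. This gives
\begin{equation}\label{eq:G1}
\big|\Gamma_j-\la\Psi(P_j),i\cN_0+i\cN_j\ra\big|\lesssim\frac{|b_j||c_j|}{\lambda_j^2}+k_j\sum_{l<j}|c_l|+\sum_{l>j}\frac{|c_l|}{\lambda_l^2}\Big(\frac{\lambda_l}{\lambda_j}\Big)^a.
\end{equation}
By \eqref{eq:c}, these terms obey both bounds. For the last sum we use $a-1>\gamma_0$ in \eqref{eq:Glin}, and $(\lambda_l/\lambda_j)^a\leq\delta_l$ in \eqref{eq:Gquad}.

\textbf{The term $\cN_0$.}
Let $s:=\log r$ and $w_l:=r^aW_{\lambda_l}\simeq\eee^{-a|s-\log\lambda_l|}$. On $\Omega_l$ we have
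\[
|\cN_0|\lesssim W_{\lambda_l}^\alpha V_l,\qquad|\cN_0-f'(U_l)(U-U_l)|\lesssim W_{\lambda_l}^{\alpha-1}V_l^2+V_l^{1+\alpha}.
\]
Using the first bound for $l\neq j$ and the second for $l=j$, we get
\[
\int W_{\lambda_j}\big|\cN_0-1_{\Omega_j}f'(U_j)(U-U_j)\big|\ud x\leq o_\eps(1)\sum_{l\neq j}\int w_jw_l^{1+\alpha/2}\ud s\leq o_\eps(1)(\delta_j+\delta_{j+1}).
\]
In $f'(U_j)(U-U_j)$, the bubble $U_l$ contributes $O(\int w_j^{1+\alpha}w_l\ud s)$. This is $O(\delta_{j+1})$ for $l>j$, and $o_\eps(1)\delta_j$ for $l<j-1$. On the rescaled region $\Omega_j$ we have $S_j^{-1}U_{j-1}=\delta_j(\eee^{-i\varphi_j}+o_\eps(1))$. Moreover,
\[
if'(W)\eee^{-i\varphi}=W^\alpha\big(\sin\varphi+i(1+\alpha)\cos\varphi\big),\qquad-(1+\alpha)\int W^\alpha\Lambda W=a\int W^{1+\alpha}.
\]
Therefore
\[
\la\Psi(P_j),i\cN_0\ra=v_j+o_\eps(1)k_j+O(\lambda_j^{-2}\delta_{j+1}).
\]
The errors obey \eqref{eq:Glin}. They also obey \eqref{eq:Gquad}, since for $j<J$
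\begin{equation}\label{eq:inner}
\lambda_j^{-2}\delta_{j+1}=\lambda_{j+1}^{-2}\delta_{j+1}^{1+2/a}\leq\cI.
\end{equation}

\textbf{The term $\cN_j$.}
We have $|\cN_j|\lesssim r^{-2}|g|$ everywhere, with an extra factor $o_\eps(1)$ on $\Omega_j$. Also $\|m^{-1}\Psi(P_j)\|_{L^2}\lesssim(m_j\lambda_j)^{-1}$, with an extra factor $o_\eps(1)$ on the complement of $\Omega_j$. This completes the proof of \eqref{eq:Glin}.

If $N\geq6$, then $|f'(z+z')-f'(z)|\lesssim\min(|z|^{\alpha-1}|z'|,|z'|^\alpha)$. Hence
\[
W_{\lambda_j}|\cN_j|\lesssim W_{\lambda_j}^\alpha|g|^2+|b_j|W_{\lambda_j}^{1+\alpha}|g|+\sum_{l\neq j}\min\big(W_{\lambda_j}^\alpha W_{\lambda_l},W_{\lambda_j}W_{\lambda_l}^\alpha\big)|g|.
\]
Since $\lambda_j^{-2}W_{\lambda_j}^\alpha\lesssim r^{-4}$, the first two terms contribute $O(\cD^*)$. For the third, we split the integral at $r^2=\lambda_j\lambda_l$ and use $a\geq2$ to find
\[
\lambda_j^{-4}\int\eee^{2s}\min(w_j^\alpha w_l,w_jw_l^\alpha)^2\ud s\lesssim\lambda_j^{-2}(\delta_j+\delta_{j+1}).
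\]
The Cauchy--Schwarz inequality and \eqref{eq:inner} give \eqref{eq:Gquad}.
\end{proof}

We now show that $\Gamma_j$ is almost a derivative. Set
\[
\mu(t):=\max_j\int\lambda_j^{-2}W_{\lambda_j}|g|\ud x\quad(N\geq7),\qquad\mu(t):=\int r^{-4}|g|\ud x\quad(N=6).
\]
For $N\geq7$ we have $\mu\lesssim\|g\|_*$.

\begin{lemma}\label{lem:mod}
Let $N\geq6$. If $N=6$, assume that $\mu$ is bounded, and let the constants depend on its bound. There are locally absolutely continuous functions $\wt P_j=(\wt\theta_j,\log\wt\lambda_j)$ such that
\begin{equation}\label{eq:mod}
|\wt P_j-P_j|\lesssim\mu,\qquad|\wt P_j'-v_j|\lesssim(o_\eps(1)+\mu)k_j+(k_j\cD^*)^{1/2}+\cD^*.
\end{equation}
\end{lemma}
\begin{proof}
Let $g^s:=(1-\chi(\eee^{-s}x))g$. For fixed $t$, solve
\[
\partial_sP=-\la\Psi(P),\partial_sg^s\ra,\qquad P(t,-\infty)=P_j(t).
\]
The solution is global and $|P-P_j|\lesssim\mu$. For $N\geq7$ this follows from the smallness of $\mu$, and for $N=6$ from $|\Psi|\lesssim r^{-4}$. Set $\wt P_j(t):=P(t,+\infty)$.

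Consider $\Gamma(t,s):=\partial_tP+\la\Psi(P),\partial_tg^s\ra$, which equals $\Gamma_j$ at $s=-\infty$. In $\partial_s\Gamma$ the mixed derivatives of $g^s$ cancel:
\[
\partial_s\Gamma=\la\partial_P\Psi\cdot\partial_sP,\partial_tg^s\ra-\la\partial_P\Psi\cdot\partial_tP,\partial_sg^s\ra.
\]
(To justify this, start the differential equation at a finite $s_0$ and let $s_0\to-\infty$.) Thus $|\partial_s\Gamma|\lesssim\xi(|\Gamma|+\eta)$, where
\[
\xi(s):=\int_{\eee^s\leq r\leq2\eee^s}\lambda_j^{-2}W_{\lambda_j}|g|\ud x,\qquad\eta(s):=\int_{r\geq\eee^s}\lambda_j^{-2}W_{\lambda_j}\big(r^{-1}|\nabla g|+|G|\big)\ud x.
\]
Clearly $\int\xi\ud s\lesssim\mu$. By \eqref{eq:c}, the function $H:=r^{N/2}(r^{-2}|g|_1+|G|)$ satisfies $\int H^2\ud r/r\lesssim\cD$. Since $N\geq6$, we have $r^{N/2}\lambda_j^{-2}W_{\lambda_j}\lesssim r^{-1}$. Hence
\[
\int\xi\eta\ud s\lesssim\iint_{r\leq2\rho}\frac r\rho H(r)H(\rho)\frac{\mathrm dr}r\frac{\mathrm d\rho}\rho\lesssim\cD.
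\]
Gronwall's inequality gives $|\Gamma(t,s)-\Gamma_j|\lesssim\mu|\Gamma_j|+\cD$. Finally $|\partial_tP-\Gamma|\lesssim\eta$, and $\eta$ tends to $0$ as $s\to\infty$ and is dominated by $\lambda_j^{-1}\cD^{1/2}\in L^1_{\rm loc}$. So $\wt P_j$ is locally absolutely continuous, with $|\wt P_j'-\Gamma_j|\lesssim\mu|\Gamma_j|+\cD$. We conclude by \eqref{eq:Gquad}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{The space-time bound}
We keep the assumptions of Section~\ref{sec:mod}. Since
\[
|u|^{2+\alpha}\lesssim|U|^{2+\alpha}+\eps_0^\alpha r^{-2}|g|^2,
\]
conservation of energy and Hardy's inequality show that $g$ is bounded in $\cE$.

\begin{proposition}\label{prop:st}
If $\eps_0$ is small enough, then $\int_{T_-}^{T_0}\cD^*\ud t<\infty$. If $N\in\{5,6\}$, then for $T_-<t_1<t_2\leq T_0$,
\begin{equation}\label{eq:st}
\int_{t_1}^{t_2}\cD_m\ud t\lesssim\|\eee^{i(t-t_1)\Delta}g(t_1)\|_{L^2(\bR;X_m)}^2+\sum_j(m_j^2\delta_j)(t_1)+\sum_j(m_j^2\delta_j)(t_2).
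\end{equation}
\end{proposition}
\begin{proof}
We know that $g\in L^2([t_1,t_2];X_m)$. Duhamel's formula, Proposition~\ref{prop:lin}, Lemma~\ref{lem:basic} and \eqref{eq:G} give
\begin{equation}\label{eq:st1}
\int_{t_1}^{t_2}\cD_m\ud t\lesssim\|\eee^{i(t-t_1)\Delta}g(t_1)\|_{L^2(\bR;X_m)}^2+\int_{t_1}^{t_2}\cI_m\ud t.
\end{equation}
It remains to bound the last integral. Observe that if $P_{j-1}$ is frozen and $P_j'=v_j$, then
\begin{equation}\label{eq:lyap}
(\delta_j^\sigma\sin\varphi_j)'=a\omega\,\delta_j^\sigma k_j\big(\sigma\sin^2\varphi_j+\cos^2\varphi_j\big)\geq a\omega\sigma\lambda_j^{-2}\delta_j^{1+\sigma}.
\end{equation}
Below, $\wt\delta_j$ and $\wt\varphi_j$ are formed from the modified parameters as in \eqref{eq:delta}.

\textbf{Case $N\geq7$.}
Take $\wt P_j$ from Lemma~\ref{lem:mod} and let $\cM:=\sum_{j\geq2}\wt\delta_j^\sigma\sin\wt\varphi_j$. After multiplication by $\delta_j^\sigma$, the errors in \eqref{eq:mod} are $o_\eps(1)\cD^*$. The motion of $\wt P_{j-1}$ contributes $O(\delta_j^\sigma(k_{j-1}+\cD^*))$, and
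\[
\delta_j^\sigma k_{j-1}=\big(\lambda_{j-1}^{-2}\delta_j^{1+\sigma}\big)^{\frac\sigma{1+\sigma}}\big(\lambda_{j-1}^{-2}\delta_{j-1}^{1+\sigma}\big)^{\frac1{1+\sigma}}\leq o_\eps(1)\cI.
\]
So \eqref{eq:lyap} gives $\cM'\geq a\omega\sigma\cI-o_\eps(1)\cD^*$. The function $\cM$ is bounded, and \eqref{eq:b} gives
\begin{equation}\label{eq:Dstar}
\int_{t_1}^{t_2}\cD^*\ud t\lesssim1+\int_{t_1}^{t_2}\cD\ud t.
\end{equation}
With \eqref{eq:st1} and \eqref{eq:kato} we get $\int_{t_1}^{t_2}\cD^*\lesssim1+\|g(t_1)\|_\cE^2$, which is bounded.

\textbf{Case $N\in\{5,6\}$.}
Here we use $\wt P_j:=P_j+\big\la\chi\big(\frac{\cdot}{R\lambda_j}\big)\Psi(P_j),g\big\ra$, with a large constant $R$. Then $|\wt P_j-P_j|\leq C_R\eps$ and
\[
\wt P_j'=\Gamma_j-\big\la\big(1-\chi\big(\tfrac{\cdot}{R\lambda_j}\big)\big)\Psi(P_j),\partial_tg\big\ra+O(C_R\eps|P_j'|).
\]
By \eqref{eq:c}, \eqref{eq:Glin} and the bound $\|r^{\gamma_0}W\|_{L^2(r\geq R)}\lesssim R^{-1/4}$,
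\[
|\wt P_j'-v_j|\lesssim\big(R^{-1/4}+C_Ro_\eps(1)\big)(m_j\lambda_j)^{-1}\cD_m^{1/2}.
\]
In particular $|\wt P_{j-1}'|\leq o_\eps(1)(m_j\lambda_j)^{-1}\cD_m^{1/2}$. Let $\cM:=\sum_{j\geq2}m(\wt\lambda_j)^2\wt\delta_j\sin\wt\varphi_j$. From \eqref{eq:lyap} and $|rm'|\leq\gamma_0m$ we obtain
\[
\cM'\geq(a-2\gamma_0)\omega\,\cI_m-C\big(R^{-1/4}+C_Ro_\eps(1)\big)\cD_m.
\]
We integrate, insert the result in \eqref{eq:st1}, and choose $R$ large and then $\eps_0$ small. This proves \eqref{eq:st}. Taking $m=1$ and using \eqref{eq:kato} and \eqref{eq:Dstar} gives $\cD^*\in L^1$.
\end{proof}

\subsection{Soliton resolution}
\begin{proof}[Proof of Theorem~\ref{thm:res}]
By Proposition~\ref{prop:st} and \eqref{eq:c}, we have $G\in L^2Y$ and $\lambda_j'\in L^2$ on $(T_-,T_0]$. By \eqref{eq:kato}, $\eee^{-it\Delta}g(t)$ converges in $\cE$ as $t\to T_-$.

If $T_-=-\infty$, then $\lambda_j=o(\sqrt{|t|})$ for all $j$. If $T_->-\infty$, then $\lambda_j$ has a limit. When this limit is positive, $\theta_j$ and $b_j$ converge by \eqref{eq:c}, so $U_j$ converges in $\cE$ and we include its limit in $u^*$. When the limit is zero, $\lambda_j=o(\sqrt{t-T_-})$. This must happen for some $j$, since otherwise $u(t)$ would converge in $\cE$ and the solution would extend past $T_-$.

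For each bubble not included in $u^*$, the time variable $\int\lambda_j^{-2}\ud t$ thus ranges over a half-line. In this variable $b_j^2+\delta_j^{1+\sigma}$ is integrable by Proposition~\ref{prop:st}, and Lipschitz by \eqref{eq:c}. Hence it tends to $0$, which gives \eqref{eq:res}.
\end{proof}

Conversely, suppose that \eqref{eq:res} holds with $T_-=-\infty$. Then $d_J(u(t))\to0$, and Section~\ref{sec:mod} applies after decreasing $T_0$. The pairs $P_j$ defined by \eqref{eq:orth} differ by $o(1)$ from those in \eqref{eq:res}, with phases modulo $2\pi$. Moreover $\eps(t)\to0$ and $\eee^{-it\Delta}g(t)\to u^*$ in $\cE$. From now on the constants may depend on $u$.

\subsection{Non-existence in dimension 5}
\begin{proof}[Proof of Theorem~\ref{thm:five}]
Let $u$ be a pure $J$-bubble with $J\geq2$, and for later use let $N\in\{5,6\}$. The function $D(t):=\int_{-\infty}^t\cD\ud t'$ is finite and strictly positive. Letting $t_1\to-\infty$ in \eqref{eq:st} gives $D\lesssim\max_j\delta_j$. Since $\cD\geq\lambda_j^{-2}\delta_j^2=\lambda_{j-1}^{-2}\delta_j^{2-2/a}$, we get
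\begin{equation}\label{eq:D}
D'\gtrsim\lambda_1^{-2}D^{2-2/a}.
\end{equation}
For $N=5$ this reads $(D^{1/3})'\gtrsim\lambda_1^{-2}$. Hence $\int_{-\infty}^{T_0}\lambda_1^{-2}\ud t<\infty$, which contradicts $\lambda_1=o(\sqrt{|t|})$.
\end{proof}

\subsection{Classification}
\begin{proof}[Proof of Theorem~\ref{thm:class}]
In Steps 1--4 we assume that $T_-=-\infty$. Step 5 excludes the other case.

\textbf{Step 1: $\mu(t)\to0$.}
This is clear for $N\geq7$. Let $N=6$, $\gamma:=\min(s,\gamma_0)$ and $m:=r^\gamma+r^{-\gamma}$. Apply \eqref{eq:st} with the bounded weight $m/(1+m/A)$. Let first $t_1\to-\infty$ and then $A\to\infty$. By \eqref{eq:kato},
\[
\int_{-\infty}^{T_0}\|G\|_{Y_m}^2\ud t\lesssim\|\eee^{it\Delta}u^*\|_{L^2X_m}^2+1<\infty.
\]
Since $g(t)=\eee^{it\Delta}u^*+\cG G(t)$, \eqref{eq:kato} shows that $g$ is bounded in $\dot H^{1-\gamma}\cap\dot H^{1+\gamma}$. By Hardy's inequality, $\|mr^{-1}g\|_{L^2}\lesssim1$. So $\mu\lesssim\|g\|_*\log\rho+\rho^{-\gamma}$ for every $\rho\geq2$, and hence $\mu\lesssim\|g\|_*^{1/2}\to0$.

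\textbf{Step 2: the phases.}
Choose $A(t)\to\infty$ with $A\cD^*\in L^1$. Then $(k_j\cD^*)^{1/2}\leq k_j/A+A\cD^*$, and \eqref{eq:mod} gives $\wt P_j'=v_j+o(k_j)+e_j$ with $e_j\in L^1$. After subtracting $\int_{-\infty}^te_j$ from $\wt P_j$, we obtain $(\hat\theta_j,\log\hat\lambda_j)=P_j+o(1)$ such that
\begin{equation}\label{eq:ode}
\hat\theta_j'=\omega k_j\big(a\cos\varphi_j+o(1)\big),\qquad(\log\hat\lambda_j)'=\omega k_j\big(\sin\varphi_j+o(1)\big).
\end{equation}
As $k_1=0$, the pair $P_1$ converges; call its limit $(\theta_*,\log\ell_1)$. For $j\geq2$ we then have $\lambda_j\to0$, which forces $\int_{-\infty}^{T_0}k_j\ud t=\infty$.

Suppose by induction that $\theta_{j-1}$ has a limit, and let $\psi:=\hat\theta_j-\lim\theta_{j-1}$. Then $\psi'=\omega k_j(a\cos\psi+o(1))$. Near $-\infty$, $\psi$ can cross the levels $2\pi\mathbb Z$ only upwards and the levels $\pi+2\pi\mathbb Z$ only downwards, so it is bounded. More generally, near $-\infty$ it crosses any given level at which the cosine is non-zero in one direction only. So $\psi$ has a limit, and this limit is a zero of the cosine because $\int k_j=\infty$. If $\sin\psi\to-1$, then \eqref{eq:ode} gives $\hat\lambda_j\to\infty$ as $t\to-\infty$, which is false. Thus $\eee^{i\varphi_j}\to i$.

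\textbf{Step 3: the scales.}
We now have
\[
(\log\hat\lambda_j)'=(\omega+o(1))\hat\lambda_j^{a-2}\lambda_{j-1}^{-a}.
\]
For $N=6$, integration gives the stated formula for $\log\lambda_j$. For $N\geq7$ it gives
\[
\lambda_j(t)^{2-a}\sim(a-2)\omega\int_t^{T_0}\lambda_{j-1}^{-a}\ud t'.
\]
Since $\beta_1=0$ and $(a-2)\beta_j=a\beta_{j-1}+1$, assertion (1) follows by induction.

\textbf{Step 4: pure multi-bubbles in dimension $6$.}
Let $u^*=0$ and $J\geq2$. Here $c>0$ denotes a constant which may decrease from line to line. By \eqref{eq:D}, $D(t)\lesssim\eee^{ct}$. Then $\|g(t)\|_\cE^2\lesssim D(t)$ by \eqref{eq:kato}, and $\delta_j^3\lesssim D$ since $|(\delta_j^3)'|\lesssim\cI$. By \eqref{eq:b}, $(b_j^2)'\geq cb_j^2-C\cD$, and integration backwards from $T_0$ gives $|b_j|\lesssim\eee^{ct}$. Using \eqref{eq:b} once more,
\[
\eps(t)+\mu(t)+\int_{-\infty}^t\cD^*\ud t'\lesssim\eee^{ct}.
\]
By \eqref{eq:mod}, $P_1$ converges exponentially. Since $k_2=\lambda_1^{-2}$, the function $\psi:=\wt\theta_2-\theta_*$ satisfies
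\[
\psi'=2\ell_1^{-2}\cos\psi+e,\qquad(\log\wt\lambda_2)'=\ell_1^{-2}\sin\psi+\tilde e,\qquad\int_{-\infty}^t(|e|+|\tilde e|)\ud t'\lesssim\eee^{ct}.
\]
We know that $\psi\to\frac\pi2$ modulo $2\pi$, and this equilibrium is linearly stable forward in time. Integrating from $-\infty$ shows that the convergence is exponential. Hence $\log\wt\lambda_2-t/\ell_1^2$ has a finite limit, which completes (2).

\textbf{Step 5: no blow-up in finite time.}
Suppose that \eqref{eq:res} holds with $T_->-\infty$. Now $\|u^*\|_*$ need not be small. Choose $r_0>0$ so that $\sup_{r\leq r_0}r^a|u^*|\leq\eps_0$, and take $T_0$ close to $T_-$. Since $\lambda_1\to0$, the conditions \eqref{eq:orth} only involve the region $r\leq r_0$, and they define the parameters as before. We have $b_j\to0$, $\delta_j\to0$ and $g(t)\to u^*$ in $\cE$. In the definition of $\eps(t)$ we restrict the supremum in $\|g\|_*$ to $r\leq r_0$.

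Apart from the boundedness of $g$, which is now known, Section~\ref{sec:mod} and Proposition~\ref{prop:st} used the smallness of $r^ag$ for $r\geq r_0$ in three places. The first is the smallness of $\mu$ for $N\geq7$. This persists, because the region $r\geq r_0$ contributes $O((\lambda_1/r_0)^{a-2})$. The other two are \eqref{eq:N} and the bound on $\cN_j$ in the proof of \eqref{eq:Glin}. Both acquire an extra term $C1_{r\geq r_0}r^{-2}|g|_1$. Its norm in $L^2(m^2\ud x)$ is bounded, uniformly in time and in $m\leq r^{\gamma_0}+r^{-\gamma_0}$.

As the time interval is finite, this only adds a constant to the right-hand sides of \eqref{eq:st1} and \eqref{eq:st}. So $\cD^*\in L^1$. For $N=6$, the argument of Step 1, with Duhamel's formula starting at $T_-$, shows that $\mu$ is bounded. Lemma~\ref{lem:mod} with $j=1$ now shows that $\wt P_1'\in L^1$ and that $\wt P_1-P_1$ is bounded. Hence $\log\lambda_1$ is bounded, contradicting $\lambda_1\to0$.
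\end{proof}

\end{document}
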